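# Smoothed Polynomial Time for Local Search and for Tâtonnement with Chores

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computing a competitive equilibrium for chores to high precision is CLS-complete, yet tâtonnement finds one quickly in practice. We show that this hardness does not survive a small random perturbation of the market.

For CES disutilities, a fully distributed tâtonnement reaches accuracy ε in poly·log(1/ε) rounds. The previous guarantee was O(1/ε²). For linear disutilities, an exact equilibrium can be computed in smoothed quasi-polynomial time.

The method extends well beyond markets. Every local search problem whose objective is linear in the perturbed weights, with polynomially bounded integer coefficients, can be solved exactly in smoothed polynomial time. This includes local max-cut on arbitrary graphs and pure Nash equilibria of congestion games. All our algorithms run a descent method while the instance follows a random walk that *ends* at the input.

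## 1. Introduction

### 1.1 Previous results

A chores market has $m$ divisible chores in unit supply and $n$ agents with earning requirements $B_i>0$, where $\sum_iB_i=1$. Agent $i$ has disutility $(\sum_j(d_{ij}x_j)^\rho)^{1/\rho}$ with $d_{ij}>0$. The market is *linear* if $\rho=1$ and *CES* if $\rho>1$. At a competitive equilibrium (CE), each agent earns $B_i$ at least disutility and every chore is exactly allocated.

Chaudhury, Kroer, Mehta and Nan [1] introduced *multiplicative tâtonnement*,
$$p_j\leftarrow p_j(1+\eta y_j),\tag{1}$$
where $y_j$ is the excess supply of chore $j$. It is fully distributed, since each price reacts only to its own signal. They proved that it reaches an ε-approximate CE of a CES market in $O(1/\varepsilon^2)$ rounds, and they observed much faster convergence in experiments.

Other general algorithms also have bounds polynomial in $1/\varepsilon$ [2, 3, 4], or converge linearly at an uncontrolled, instance-dependent rate [5]. Exact polynomial algorithms for linear markets are known when $n$ or $m$ is fixed [6], or when $d$ has rank at most two [7].

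In the worst case there is a barrier. Exact CE for linear markets is CLS-complete [7, 8]. So is ε-approximate CE for each fixed rational $\rho>1$, with ε given in binary [7]. This leaves the question of whether hard markets are robust or isolated, which is the subject of smoothed analysis [9]. We know of no smoothed bound for these problems.

The same question has been studied at length for discrete local search.

- For local max-cut, which is PLS-complete [10], smoothed polynomial bounds are known for graphs of logarithmic degree [11] and complete graphs [12]. For arbitrary graphs, the best bound we know for any algorithm is $\phi\, n^{O(\sqrt{\log n})}$ [13], improving [14]. Here $\phi$ bounds the noise density.
- For network coordination games and congestion games, smoothed polynomial bounds cover restricted classes [15, 16] or approximate equilibria [17].

These papers bound *every* improving sequence. That approach cannot work in general, because improving sequences for 3-FLIP can remain superpolynomial after smoothing [18]. The general theorem of Beier and Vöcking [19] concerns global optima and does not apply to local search.

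### 1.2 The perturbation model

Let $\phi\ge1$. A random vector $w\in\mathbb R^k$ is **$\phi$-diffuse** if, for every $z$, the laws of $w+z$ and $w$ are within total variation distance $\phi\|z\|_1$. Independent coordinates with unimodal densities bounded by $\phi$ have this property. In particular, an adversarial vector plus Gaussian or uniform noise of size $\sigma\le 1$ is $(1/\sigma)$-diffuse.

For a disutility matrix $d$ and $\theta\in\mathbb R^m$, put $d^\theta_{ij}=d_{ij}e^{\theta_j}$. A random matrix $d$ is **$\phi$-diffuse** if, for every $\theta$, the laws of $d^\theta$ and $d$ are within distance $\phi\|\theta\|_1$. A matrix is **$D$-bounded** if $\max d_{ij}/\min d_{ij}\le D$. Two examples:

- The $d_{ij}$ are independent and uniform on adversarial subintervals of $(0,1]$ of length $\sigma$. Then $\phi=n/\sigma$ works, and $d$ is $nm/(\sigma\gamma)$-bounded with probability at least $1-\gamma$.
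- The disutilities $\bar d$ are adversarial and only the supplies $s_j$ are perturbed, with $\log s$ diffuse. Rescaling to unit supplies gives the diffuse matrix $d_{ij}=\bar d_{ij}s_j$.

Earning requirements are never perturbed. The algorithm receives only the perturbed instance and must solve that instance. Throughout, $\gamma\in(0,1)$, and probabilities are over both the input and the algorithm's coins.

### 1.3 New results

A *linear local search problem* has solutions $x$ with feature vectors $\chi(x)\in\{-M,\dots,M\}^k$, a neighborhood for each solution, and an initial solution. None of these depends on the weights $w$. A solution is *locally optimal* if no neighbor has smaller cost $\langle w,\chi(\cdot)\rangle$. Given a solution and any integer weight vector, an oracle returns a strictly better neighbor or reports that there is none.

**Theorem 1 (local search).** *Suppose that either*

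*(a) $w$ is $\phi$-diffuse and $\mathbb E|w_i|\le1$ for all $i$; or*

*(b) the $w_i$ are independent with arbitrary densities on $[-1,1]$ bounded by $\phi$, and the algorithm can evaluate their distribution functions.*

*Then a randomized algorithm finds an exact local optimum for $w$ with probability at least $1-\gamma$. It uses $O(k^7M^2\phi^2/\gamma^4)$ oracle calls and polynomially many other operations, and it never outputs a wrong answer.*

Trying $\gamma=\frac12,\frac14,\dots$ until success gives smoothed polynomial time in the sense of [19]. The theorem applies with $M=1$ to:

- local max-cut on every graph, under FLIP or any other polynomial-size neighborhood;
- weighted Max-SAT under flips, and the travelling salesman problem under $r$-opt for fixed $r$;
- pure Nash equilibria of network coordination games;
- pure Nash equilibria of congestion games with listed strategies, since Rosenthal's potential is linear in the delay tables.

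By contrast, bimatrix Nash equilibrium has no smoothed polynomial algorithm unless PPAD has randomized polynomial algorithms [20].

**Theorem 2 (CES chores).** *Fix $\rho>1$ and let $d$ be $\phi$-diffuse. There are $R=\mathrm{poly}(m,D,\phi,1/\gamma)$ and a fully distributed price dynamics that coincides with (1) after at most $R$ rounds and has the following property. With probability at least $1-\gamma-\Pr[d\text{ is not }D\text{-bounded}]$, the prices converge to exact CE prices $p^*$ of $d$. Moreover, for every $\varepsilon\le\frac12$, after $R\log(1/\varepsilon)$ rounds they are within $\varepsilon$ of $p^*$ and all $|y_j|\le\varepsilon$.*

**Theorem 3 (linear chores).** *Let $\rho=1$, let $d$ be $\phi$-diffuse, and let all $B_i\ge1/D$. With probability at least $1-\gamma-\Pr[d\text{ is not }D\text{-bounded}]$, a randomized algorithm computes an exact CE in time $((n+m)D\phi/\gamma)^{O(\log(n+m))}$.*

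This includes the fair-division case of equal incomes. The proof of Theorem 2 also gives a result for general nonconvex optimization. (A different, Wishart, perturbation model for continuous optimization is studied in [21].)

**Theorem 4 (smooth functions).** *Let $F:\mathbb R^m\to\mathbb R$ have a Hessian that is bounded by $L$ and $L$-Lipschitz, and suppose $F(q)\ge F(0)+2\|q\|_1-L$. Let $w$ be $\phi$-diffuse. With probability at least $1-\gamma-\Pr[\|w\|_\infty>1]$, a point within $\varepsilon\le\frac12$ of a strict local minimizer of $F(q)-\langle w,q\rangle$ can be found with $\mathrm{poly}(m,L,\phi,1/\gamma)\log(1/\varepsilon)$ gradient evaluations.*

**Scope.** Theorem 3 is quasi-polynomial, and we leave a polynomial bound open. The results are tail bounds for specific algorithms. They do not bound expected running time, or FLIP with an arbitrary pivot rule. Theorems 2–4 use exact real arithmetic, including exp and log, and Theorem 3 samples Gaussians. Theorem 1 reads only logarithmically many bits after the binary point of each weight.

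## 2. Ending a random walk at the input

Suppose the instance moves by a random walk with steps of size $\delta$ while a descent method runs. The walk adds almost nothing to the objective in expectation, so the total expected descent is bounded.

In the discrete setting, any time at which the solution is not robustly locally optimal yields descent of order $\delta$. So there are only about $1/\delta$ such times. The walk, however, needs about $1/\delta^2$ steps to move appreciably. At most times, therefore, the current instance is solved exactly. The following lemma lets us make one such typical instance equal to the input.

Write $X\oplus z$ for $w+z$ or $d^z$, as appropriate.

**Lemma 5.** *Let $X$ be $\phi$-diffuse. Let $\theta=(\theta_t)$ be a random path with $\theta_0=0$ and let $\tau$ be a random time, with $(\theta,\tau)$ independent of $X$. Let $\mathcal A(X_0,\theta,\tau)$ be a procedure that tries to solve the instance $X_0\oplus\theta_\tau$. Then*
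$$\Pr[\mathcal A(X\oplus(-\theta_\tau),\theta,\tau)\text{ fails}]\le\Pr[\mathcal A(X,\theta,\tau)\text{ fails}]+\phi\,\mathbb E\|\theta_\tau\|_1 .$$

*Proof.* Given $(\theta,\tau)$, the laws of the two first arguments are within distance $\phi\|\theta_\tau\|_1$. Average over $(\theta,\tau)$. ∎

The run on the left is our algorithm, and its target instance is exactly $X$. The run on the right is the **forward run**, which we analyze. Its state at time $t$ depends only on $X$ and $\theta_0,\dots,\theta_t$, so the next increment is independent of that state. The time $\tau$ is always drawn independently of the walk.

Auxiliary notation below is local to each section.

## 3. Local search: proof of Theorem 1

Let $\mathbf e_i$ denote the unit vectors. Call $x$ **certified** at $W\in\mathbb Z^k$ if it is locally optimal for all $2k$ vectors $W\pm k\mathbf e_i$. This can be tested with $2k$ oracle calls.

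The weight vectors for which $x$ is locally optimal form a convex cone. The convex hull of the vectors $W\pm k\mathbf e_i$ contains $W+[0,1]^k$. Hence, for any positive integer $N$, a solution certified at $\lfloor Nw\rfloor$ is an exact local optimum for $w$.

Given integer vectors $W_0,W_1,\dots$, let $x_0$ be the initial solution. Obtain $x_t$ from $x_{t-1}$ by one oracle call with weights $W_t$, staying put if there is no better neighbor. Draw $\tau$ uniformly from $\{0,\dots,T-1\}$, and output $x_\tau$ if it is certified at $W_\tau$.

The gain $\Gamma_t=\langle W_t,\chi(x_{t-1})-\chi(x_t)\rangle$ is nonnegative, and it is at least 1 whenever the oracle moves. With $V_t=\langle W_t,\chi(x_t)\rangle$, we have
$$\sum_{t=1}^T\Gamma_t=V_0-V_T+\sum_{t=1}^T\langle W_t-W_{t-1},\chi(x_{t-1})\rangle.\tag{2}$$

**Case (a).** Set
$$T=\lceil3600\,k^7M^2\phi^2/\gamma^4\rceil,\qquad N=\lceil2\phi k^{3/2}\sqrt T/\gamma\rceil.$$
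In the forward run, $W_0=\lfloor Nw\rfloor$ and the increments $W_t-W_{t-1}$ are independent and uniform on $\{\pm k\mathbf e_i\}$. Put $\theta_t=(W_t-W_0)/N$, so that $W_t=\lfloor N(w+\theta_t)\rfloor$. For $t\le T$,
$$\mathbb E\|\theta_t\|_1\le k^{3/2}\sqrt T/N\le\gamma/(2\phi).$$

The last sum in (2) has mean zero. Also $\mathbb E\|W_0\|_1\le2kN$ and $\mathbb E\|W_T-W_0\|_1\le N$. Therefore $\sum_t\mathbb E\Gamma_t\le5kMN$.

If $x_{t-1}$ is not certified at $W_{t-1}$, then $\Gamma_t\ge1$ with conditional probability at least $1/(2k)$. So the forward run fails with probability at most
$$\frac{2k\cdot5kMN}{T}\le\frac{30\,\phi k^{7/2}M}{\gamma\sqrt T}\le\frac\gamma2.$$
Lemma 5 adds at most $\gamma/2$.

**Case (b).** Here we replace Lemma 5 by a reversible Markov chain. Set
$$\beta=\gamma/(3k),\qquad N=\lceil108\,k^3M\phi/\gamma^2\rceil,\qquad T=N^2,$$
and let $I=\{-N,\dots,N-1\}$. Let $\pi_i$ be the mixture of the law of $\lfloor Nw_i\rfloor$, with weight $1-\beta$, and the uniform law on $I$, with weight $\beta$. Then $\beta/(2N)\le\pi_i(u)\le\phi/N$ for $u\in I$. The product $\pi$ of the $\pi_i$ is within distance $\gamma/3$ of the law of $\lfloor Nw\rfloor$.

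From a state $U\in I^k$, propose a uniformly random step $\pm k\mathbf e_i$. If it stays in $I^k$, accept it with probability
$$\frac{\beta}{2N\pi_i(U_i)}\in\Big[\frac\beta{2\phi},1\Big].$$
Otherwise stay at $U$. This chain satisfies detailed balance for $\pi$.

The algorithm runs the chain for $\tau$ steps from $\lfloor Nw\rfloor$ and uses the reversed path as $W_0,\dots,W_\tau$. By reversibility, at a cost of $\gamma/3$ in probability we may analyze a stationary chain $W_0,\dots,W_T$ instead.

Call the $k$ smallest and $k$ largest elements of $I$ *extreme*. The drift of coordinate $i$ at $U$ is zero unless $U_i$ is extreme, and then its absolute value is $\beta/(4N\pi_i(U_i))$. Its mean absolute value under $\pi$ is thus $k\beta/(2N)\le1/N$. By (2),
$$\sum_t\mathbb E\Gamma_t\le2kMN+TkM/N=3kMN.$$

An uncertified state with no extreme coordinate yields a gain of at least 1 with probability at least $\beta/(4k\phi)$. Some coordinate is extreme with probability at most $2k^2\phi/N$. The total failure probability is therefore at most
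$$\frac\gamma3+\frac{2k^2\phi}{N}+\frac{12k^2M\phi}{\beta N}\le\gamma.\qquad∎$$

## 4. Smooth dynamics: proofs of Theorems 2 and 4

### 4.1 A general statement

Let $Q\subset\mathbb R^m$ be closed and convex, and let $\mathcal L$ be the linear space parallel to its affine hull. Fix $q_0\in Q$, $\Lambda\ge1$ and $\eta=1/\Lambda$. Unmarked norms are Euclidean.

Consider a real function $f(q,\theta)$ and an $\mathcal L$-valued vector field $v(q,\theta)$. A *step* is the map $q\mapsto q+\eta v(q,\theta)$. Let $H=-D_qv$, an operator on $\mathcal L$. Assume the following on $Q\times[-1,1]^m$.

- **(A1)** A step stays in $Q$ and decreases $f(\cdot,\theta)$ by at least $\frac\eta2\|v\|^2$.
- **(A2)** $f\ge f(q_0,0)-\Lambda$ and $\nabla_\theta^2f\preceq\Lambda I$.
- **(A3)** The derivative of $v$ in $(q,\theta)$ is bounded by $\Lambda$ and is $\Lambda$-Lipschitz.
- **(A4)** At each point, $H$ is self-adjoint for some inner product on $\mathcal L$ whose norm satisfies $\|u\|\le\|u\|_*\le\Lambda\|u\|$. Every eigenvector $h$ with $\|h\|_*=1$ satisfies $\max_j|\langle\partial_{\theta_j}v,h\rangle_*|\ge1/\Lambda$.

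For $K\ge1$, put $N=\lfloor32K\Lambda^5\rfloor+1$. Call $(q,\theta)$ **locked** if the iterates $q^k$ from $q$, with $\theta$ held fixed, converge to a zero $q^*$ of $v(\cdot,\theta)$ at which $H$ has positive spectrum, and
$$\max\{\|q^k-q^*\|,\ \|v(q^k,\theta)\|\}\le\Big(1-\frac1{4N}\Big)^k\quad\text{for all }k\ge0.$$

The next lemma says that a state is either locked or yields substantial descent when shaken. Its two-trajectory argument is adapted from analyses of saddle-point escape [22].

**Lemma 6.** *There is $\delta_0=1/\mathrm{poly}(\Lambda,K)\le\frac12$ with the following property. Let $0<\delta\le\delta_0$, $q\in Q$ and $\|\theta\|_\infty\le\frac12$. Draw $\zeta$ uniformly from $\{\pm\delta\}^m$. Let $\Gamma$ be the decrease of $f(\cdot,\theta+\zeta)$ during $N$ steps from $q$ with parameter $\theta+\zeta$. If $(q,\theta)$ is not locked, then $\Pr[\Gamma>K\delta^2]\ge\frac12$.*

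*Proof.* In this proof, $O(\cdot)$ hides factors polynomial in $\Lambda$ and $K$ and independent of $\delta$. Call $\zeta$ *quiet* if $\Gamma\le K\delta^2$. Suppose that more than half of the $\zeta$ are quiet. We show that $(q,\theta)$ is locked. Take $H$ and the inner product at $(q,\theta)$.

*Quiet trajectories are short.* For a quiet $\zeta$, let $v_0,v_1,\dots$ be the values of $v$ along the trajectory. By (A1) and Cauchy–Schwarz,
$$\eta\sum_{k<N}\|v_k\|^2\le2K\delta^2,\qquad\sum_{k<N}\|v_k\|=O(\delta).$$
So the trajectory stays within $O(\delta)$ of $q$. By (A3), $\|v(q,\theta)\|=O(\delta)$ and
$$v_{k+1}=(I-\eta H)v_k+O(\delta)\|v_k\|.\tag{3}$$

*Every eigenvalue $\lambda$ of $H$ satisfies $\eta\lambda\ge1/(2N)$.* Suppose not. Let $h$ be a corresponding eigenvector with $\|h\|_*=1$, and take $j$ from (A4).

Some two quiet vectors differ only in coordinate $j$. Their values of $\langle v_0,h\rangle_*$ differ by at least $2\delta/\Lambda-O(\delta^2)$. So one of them has $|\langle v_0,h\rangle_*|\ge\delta/\Lambda-O(\delta^2)$. Along its trajectory, (3) gives
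$$|\langle v_{k+1},h\rangle_*|\ge\Big(1-\frac1{2N}\Big)|\langle v_k,h\rangle_*|-O(\delta)\|v_k\|.$$
Hence, for all $k<N$ and small enough $\delta_0$,
$$|\langle v_k,h\rangle_*|\ge\frac{\delta}{2\Lambda}-O(\delta^2)\ge\frac\delta{4\Lambda}.$$
Then $\|v_k\|\ge\delta/(4\Lambda^2)$, and (A1) gives $\Gamma\ge N\delta^2/(32\Lambda^5)>K\delta^2$. This contradicts quietness.

*Linear convergence.* By (A3), every eigenvalue also satisfies $\eta\lambda\le1$. Thus $\|I-\eta H\|_*\le1-1/(2N)$.

Now iterate from $q$ with $\theta$ fixed, and reuse the notation $v_k$. We know that $\|v_0\|_*=O(\delta)$. We claim that
$$\|v_k\|_*\le\Big(1-\frac1{4N}\Big)^k\|v_0\|_*.$$
If this holds up to $k$, then $q^0,\dots,q^{k+1}$ lie within $4N\eta\|v_0\|_*=O(\delta)$ of $q$. So (3) holds with a constant independent of $k$, which proves the claim for $k+1$ when $\delta_0$ is small.

Summing the steps shows convergence to a zero $q^*$ at the required rate. Since $\|q^*-q\|=O(\delta)$, the eigenvalues of $H(q^*,\theta)$ are at least $1/(2N\eta)-O(\delta)>0$. ∎

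Now set
$$s=\frac{\gamma}{4m\phi},\qquad K=\frac{16\Lambda}{\gamma s^2},\qquad T=\lceil s^2/\delta_0^2\rceil,\qquad\delta=\frac s{\sqrt T}.$$
Both $N$ and $T$ are polynomial in $m,\Lambda,\phi,1/\gamma$. Let $\theta_t$ have independent increments uniform on $\{\pm\delta\}^m$. Obtain $q_t$ from $q_{t-1}$ by $N$ steps with parameter $\theta_t$. Draw $\tau$ uniformly from $\{0,\dots,T-1\}$.

**Proposition 7.** *With probability at least $1-\gamma/2$, the walk stays in $[-\frac12,\frac12]^m$ and $(q_\tau,\theta_\tau)$ is locked. Moreover, $\phi\,\mathbb E\|\theta_\tau\|_1\le\gamma/4$.*

*Proof.* The second claim follows from $\mathbb E\|\theta_\tau\|_1\le ms$.

Stop the process when the walk first leaves $[-\frac12,\frac12]^m$. By Kolmogorov's inequality, this happens by time $T$ with probability at most $4ms^2\le\gamma/4$.

By (A2), each increment of $\theta$ raises $f$ by at most $\Lambda m\delta^2/2$ in conditional expectation. So the expected total descent of the stopped process is at most $\Lambda+\Lambda ms^2/2\le2\Lambda$.

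By Lemma 6, each unlocked time before stopping contributes at least $K\delta^2/2$ in expectation. The expected number of such times is therefore at most $4\Lambda/(K\delta^2)=\gamma T/4$. ∎

The procedure $\mathcal A$ computes $q_\tau$ and then continues stepping with $\theta_\tau$ fixed. By Proposition 7 and Lemma 5, it remains to verify (A1)–(A4) with polynomial $\Lambda$. We do so for each starting instance that meets the boundedness condition of the theorem, and count the other starting instances as failures.

### 4.2 Proof of Theorem 4

Suppose $\|w\|_\infty\le1$. Take $Q=\mathbb R^m$, $q_0=0$,
$$f=F(q)-\langle w+\theta,q\rangle,\qquad v=-\nabla_qf,$$
and the Euclidean inner product. Then $H=\nabla^2F$ and $D_\theta v=I$. Conditions (A1)–(A4) hold with $\Lambda=L+m+1$. A zero of $v$ at which $H$ has positive spectrum is a strict local minimizer. ∎

### 4.3 Proof of Theorem 2

Let $d$ be $D$-bounded and put $a=\rho/(\rho-1)$. In the market $d^\theta$ at prices $q$, agent $i$ earns the fraction
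$$\alpha_{ij}=\frac{(q_j/d_{ij}^\theta)^a}{\sum_l(q_l/d_{il}^\theta)^a}$$
of her requirement from chore $j$. The total payment for chore $j$ is $b_j=\sum_iB_i\alpha_{ij}$, and $y_j=1-b_j/q_j$. Thus (1) is a step of the field $v=q-b$. On the simplex, $v$ lies in $\mathcal L=\{u:\sum_ju_j=0\}$, and its zeros are CE prices.

We use the potential of [2, 3]:
$$g(\mu)=\sum_i\frac{B_i}a\log\sum_je^{a\mu_j}d_{ij}^{-a},\qquad f(q,\theta)=g(\log q-\theta).$$
Then $b=\nabla g(\log q-\theta)$ and $\nabla_qf=\mathbf 1-y$.

**The domain.** For $\theta\in[-1,1]^m$, the matrix $d^\theta$ is $8D$-bounded. Put $U=(8mD)^a$ and $\ell=(8mD)^{-\rho}$. Since some price is at least $1/m$, we have $b_j/q_j\le Uq_j^{a-1}$. Hence $y_j\ge-U$ always, and $y_j\ge0$ when $q_j\le\ell$.

If $\Lambda\ge2U$, a step at most halves a price and never lowers a price that is at most $\ell$. So steps preserve
$$Q=\Big\{q:\ \sum_jq_j=1,\ q_j\ge\ell/2\text{ for all }j\Big\}.$$
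Let $q_0$ be the uniform vector.

**Conditions (A1)–(A3).** The partial derivatives of $g$ of orders one to three are bounded by constants depending only on $\rho$. Since $q_j\ge\ell/2$ on $Q$, the first and second derivatives of $f$ and $v$ are bounded by $\mathrm{poly}(m,D)$. This gives (A2) and (A3). Also
$$\langle\nabla_qf,v\rangle=-\sum_jv_j^2/q_j\le-\|v\|^2,$$
which gives (A1) once $\Lambda$ bounds $\|\nabla^2_qf\|$.

**Condition (A4).** Use $\langle u,u'\rangle_*=\sum_ju_ju'_j/q_j$. Let
$$G=\nabla^2g(\log q-\theta)=a\sum_iB_i\big(\operatorname{diag}(\alpha_i)-\alpha_i\alpha_i^\top\big).$$
Then $D_\theta v=G$. The operator $H=G\operatorname{diag}(q)^{-1}-I$ preserves $\mathcal L$ and is self-adjoint for this inner product.

Suppose $Hh=\lambda h$ with $h\in\mathcal L$ and $\|h\|_*=1$. Put $z_j=h_j/q_j$. Then
$$\langle\partial_{\theta_j}v,h\rangle_*=(Gz)_j=(1+\lambda)h_j.$$
On $Q$, every $\alpha_{ij}$ is at least $\omega=(\ell/(16D))^a/m$. Under the distribution $q$, the vector $z$ has mean 0 and variance 1. Therefore
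$$1+\lambda=z^\top Gz=a\sum_iB_i\operatorname{Var}_{\alpha_i}(z)\ge\omega\min_c\sum_j(z_j-c)^2\ge\omega.$$
Finally, $\max_j|h_j|\ge\sqrt{\ell/(2m)}$. So (A4) holds with $\Lambda=\mathrm{poly}(m,D)$.

Since $|y_j|\le2\|v\|/\ell$, a locked state gives the convergence claimed in the theorem.

**The dynamics is fully distributed.** The parameters and $\tau$ are fixed in advance, independently of the realized market. The manager of chore $j$ draws coordinate $j$ of the walk privately and starts with $q_j=1/m$. Phase $t\le\tau$ lasts $N$ rounds, during which she sets $u_j=\theta_{t,j}-\theta_{\tau,j}$.

In each round she posts the price $q_je^{-u_j}$ in the *true* market, observes the demand $X_j$ for her own chore, and updates
$$q_j\leftarrow q_j\big(1+\eta(1-X_je^{-u_j})\big).$$
This is exactly a step in the market $d^u$, as Lemma 5 requires. In effect, she pretends that her supply is $e^{u_j}$. From phase $\tau$ on, $u=0$ and the rule is (1). ∎

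## 5. Linear markets: proof of Theorem 3

The linear potential is not smooth, and adjacent vertex solutions can be exponentially close. So neither previous argument applies directly. We instead show that the number of nearly degenerate edges halves each time the scale shrinks by a polynomial factor.

Fix a $D$-bounded starting matrix $d$ for the forward run. Scale it so that $c_{ij}=\log d_{ij}\in[0,\log D]$. Put $\nu=n+m$ and $\operatorname{lse}(z)=\log\sum_je^{z_j}$.

### 5.1 Bases and descent

For $\mu\in\mathbb R^m$, let
$$g(\mu)=\sum_iB_i\max_j(\mu_j-c_{ij}).$$
An agent–chore edge $ij$ is *tight* if $j$ attains agent $i$'s maximum. A **basis** is a spanning tree $\mathcal T$ of the agent–chore graph whose edges are all tight for some $\mu$. It determines $\mu$ up to an additive constant. Since every chore has a tight edge, $\max\mu-\min\mu\le\log D$.

Define
$$q(\mathcal T,\theta)=\nabla\operatorname{lse}(\mu+\theta),\qquad F(\mathcal T,\theta)=g(\mu)-\operatorname{lse}(\mu+\theta).$$
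Then $q(\mathcal T,\theta)$ is a positive probability vector and $F$ is concave in $\theta$. Normalizing $\max\mu=0$ shows that
$$|F(\mathcal T,\theta)+\operatorname{lse}(\theta)|\le\log D.\tag{4}$$

For a probability vector $q$, let $b(\mathcal T,q)$ be the unique real matrix supported on $\mathcal T$ with row sums $B$ and column sums $q$. Its entry on a tree edge is $\pm(B(C)-q(C))$. Here $C$ is one side of that edge, and $B(C)$ and $q(C)$ sum over the agents and chores in $C$. Hence
$$\|b(\mathcal T,q)-b(\mathcal T,q')\|_\infty\le\|q-q'\|_1,\tag{5}$$
where $\|\cdot\|_\infty$ is the largest absolute entry.

In the market $d^\theta$ at prices $q=q(\mathcal T,\theta)$, each tree edge maximizes its agent's pay per unit of disutility. So **if $b(\mathcal T,q)\ge0$, then $q$ and $x_{ij}=b_{ij}/q_j$ form an exact CE of $d^\theta$.**

Let $b^*(q)$ minimize $\langle c,b\rangle$ over nonnegative matrices with marginals $B$ and $q$, breaking ties lexicographically. The dual problem is to minimize $g(\mu)-\langle q,\mu\rangle$.

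The tight graph of an optimal dual vertex is connected. It contains the support of $b^*(q)$, which is a forest. Extend that forest to a tight spanning tree $\mathcal T(q)$. Then $b(\mathcal T(q),q)=b^*(q)$. Minimum-cost flow algorithms compute this basis in $\mathrm{poly}(\nu)$ operations [23].

We need the standard proximity bound
$$\|b^*(q)-b^*(q')\|_\infty\le\|q-q'\|_1.\tag{6}$$
To prove it, decompose $b^*(q')-b^*(q)$ into sign-consistent paths and cycles. If a cycle $Z$ occurred, both $b^*(q)+Z$ and $b^*(q')-Z$ would be feasible. One of them would be better in cost or in the tie-breaking order, a contradiction. So only paths occur, and their total weight is $\frac12\|q-q'\|_1$.

Our descent step is a difference-of-convex iteration, an approach used for chores in [5]. Given $\mathcal T$, put
$$q=q(\mathcal T,\theta),\qquad\mathcal T'=\mathcal T(q),\qquad q'=q(\mathcal T',\theta).$$
Dual optimality gives $g(\mu)-g(\mu')\ge\langle q,\mu-\mu'\rangle$. With Pinsker's inequality,
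$$F(\mathcal T,\theta)-F(\mathcal T',\theta)\ge\sum_jq_j\log\frac{q_j}{q'_j}\ge\tfrac12\|q-q'\|_1^2.$$
The routine **Descend** repeats this step until $\|q-q'\|_1\le\delta$ and then returns $\mathcal T'$. By (4), it takes at most $1+4\delta^{-2}\log D$ steps.

### 5.2 The forward run

Define, in this order,
$$L=\lceil\log_2\nu\rceil,\qquad\beta=\frac\gamma{4L},\qquad s=\frac\gamma{8m\phi},\qquad\Phi=2\log D+2,$$
$$K=m\Big(\frac{8\Phi}{s^2}+2m+4\Big),\qquad A=\Big\lceil\frac{12\nu^8D}\beta\Big\rceil,\qquad P=\Big\lceil\frac{2KA}\beta\Big\rceil,$$
$$\delta=sP^{-L},\qquad T=P^{2L}.$$
Then $P=\mathrm{poly}(\nu,D,\phi,1/\gamma)$ and $T\delta^2=s^2$.

Let $\theta_t$ have independent $\mathcal N(0,\delta^2I)$ increments. Obtain $\mathcal T_0$ by running Descend at $\theta_0$ from $\mathcal T(\mathbf 1/m)$. For $t\ge1$, choose among **all** of $\mathcal T_0,\dots,\mathcal T_{t-1}$ a basis minimizing $F(\cdot,\theta_t)$. Run Descend from it at $\theta_t$ to obtain $\mathcal T_t$.

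Write
$$q_t=q(\mathcal T_t,\theta_t),\qquad b_t=b(\mathcal T_t,q_t),\qquad V_t=F(\mathcal T_t,\theta_t).$$
Draw $\tau$ uniformly from $\{T+1,\dots,2T\}$. The run succeeds if $b_\tau\ge0$. For the analysis we continue it to time $3T$.

By construction, $V_t\le F(\mathcal T_{t'},\theta_t)$ whenever $t'\le t$. Concavity and Jensen's inequality show that $\mathbb EV_t$ is nonincreasing. Since $\mathbb E\operatorname{lse}(\theta_{3T})\le\log m+3s^2/2$, inequality (4) gives
$$\mathbb EV_0-\mathbb EV_{3T}\le\Phi.\tag{7}$$

Each $\mathcal T_t$ equals $\mathcal T(\hat q)$ for some $\hat q$ with $\|\hat q-q_t\|_1\le\delta$. By (5) and (6),
$$b_t\ge-\delta\ \text{ entrywise},\qquad\|b_t-b_{t'}\|_\infty\le\|q_t-q_{t'}\|_1+4\delta.\tag{8}$$

### 5.3 Flows move at the scale of the noise

**Lemma 8.** *For an integer $1\le h\le T$ and $r=\delta\sqrt h$, we have $\mathbb E\|b_\tau-b_{\tau-h}\|_\infty\le Kr$.*

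*Proof.* Fix $t\in\{T+1,\dots,2T\}$ and put $\Psi(\theta)=F(\mathcal T_{t-h},\theta)-F(\mathcal T_t,\theta)$. Both bases are available at time $t+h$, so
$$V_{t+h}\le\tfrac12F(\mathcal T_{t-h},\theta_{t+h})+\tfrac12F(\mathcal T_t,\theta_{t+h})-\tfrac12|\Psi(\theta_{t+h})|.$$
By Jensen's inequality and the monotonicity of $\mathbb EV_t$,
$$\mathbb E|\Psi(\theta_{t+h})|\le2(\mathbb EV_{t-h}-\mathbb EV_{t+h}).$$

Let $z_t=\nabla\Psi(\theta_t)=q_t-q(\mathcal T_{t-h},\theta_t)$. Since $0\preceq\nabla^2\operatorname{lse}\preceq I$, the Hessian of $\Psi$ has norm at most 1. Condition on the run up to time $t$. The increment $\zeta=\theta_{t+h}-\theta_t$ is $\mathcal N(0,r^2I)$, so
$$\mathbb E_\zeta|\Psi(\theta_t+\zeta)|\ge\mathbb E_\zeta|\Psi(\theta_t)+\langle z_t,\zeta\rangle|-\tfrac12mr^2\ge\tfrac12r\|z_t\|_2-\tfrac12mr^2.$$

By (7), the average over $t$ of $\mathbb EV_{t-h}-\mathbb EV_{t+h}$ is at most $2h\Phi/T=2\Phi r^2/s^2$. Combining these bounds,
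$$\mathbb E\|z_\tau\|_2\le(8\Phi/s^2+m)\,r.$$

The map $\theta\mapsto q(\mathcal T,\theta)$ is 1-Lipschitz, so
$$\mathbb E\|q(\mathcal T_{\tau-h},\theta_\tau)-q_{\tau-h}\|_2\le\sqrt m\,r.$$
Hence $\mathbb E\|q_\tau-q_{\tau-h}\|_1\le\sqrt m\,(8\Phi/s^2+2m)\,r$. Now apply (8) and $\delta\le r$. ∎

### 5.4 Halving the degeneracy

Let $k(\kappa)$ be the number of edges of $\mathcal T_\tau$ on which $b_\tau\le\kappa$. The union bound below is in the spirit of the rank arguments of [14].

**Lemma 9.** *If $\kappa$ is a positive integer multiple of $\delta$ and $P\kappa\le s$, then*
$$\Pr\big[k(\kappa)>\tfrac12k(P\kappa)\ \text{ and }\ \|\theta_\tau\|_\infty\le1\big]\le2\beta.$$

*Proof.* Put $r=A\kappa$, $h=(r/\delta)^2$ and $R=P\kappa/2$. Then $h$ is an integer at most $T$, and $R\ge Kr/\beta$. By Lemma 8 and Markov's inequality, except with probability $\beta$,
$$\|b_\tau-b_{\tau-h}\|_\infty\le R.\tag{9}$$

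Condition on $\tau$ and on the run up to time $\tau-h$, but not on (9). Let $\mathcal H$ be the set of edges on which $b_{\tau-h}>R$. Put
$$k_0=\nu-1-|\mathcal H|,\qquad k_1=\lfloor k_0/2\rfloor+1.$$
These are now fixed, while the coordinates of $\theta_\tau$ are independent Gaussians of variance $r^2$.

Under (9), we have $\mathcal H\subset\mathcal T_\tau$, and every edge with $b_\tau>2R$ lies in $\mathcal H$. The latter gives $k_0\le k(P\kappa)$. So if (9) and the event in the lemma both hold, then $k(\kappa)\ge k_1$. Recall also that $b_\tau\ge-\delta\ge-\kappa$.

In that case there are a basis $\mathcal T\supset\mathcal H$ and a set $S$ of $k_1$ of its edges such that
$$\|\theta_\tau\|_\infty\le1\quad\text{and}\quad|b(\mathcal T,q(\mathcal T,\theta_\tau))|\le\kappa\ \text{ on every edge of }S.\tag{10}$$
There are at most $(nm)^{k_0}\nu^{k_1}\le\nu^{5k_1}$ such pairs $(\mathcal T,S)$. Fix one, let $\mu$ belong to $\mathcal T$, and write $q=q(\mathcal T,\theta_\tau)$.

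Deleting $S$ leaves components $C_0,\dots,C_{k_1}$. Under (10), each satisfies
$$|B(C_l)-q(C_l)|\le\nu\kappa<1/D,$$
where we used $\kappa\le1/A$. Since all $B_i\ge1/D$, (10) is impossible unless every component contains a chore. Assume that each does.

Under (10), every $q_j$ is at least $1/(e^2mD)$. So $\log q(C_l)$ must lie in a fixed interval of length at most $2e^2\nu^2D\kappa$. Define
$$Z_l=\log\sum_{j\in C_l}e^{\mu_j+\theta_{\tau,j}}.$$
Then each difference $Z_l-Z_0=\log q(C_l)-\log q(C_0)$ must lie in a fixed interval of length at most $4e^2\nu^2D\kappa$.

The $Z_l$ are independent. Each is the average of its Gaussian coordinates plus a function of their deviations from that average. The average is independent of the deviations and has standard deviation at least $r/\sqrt m$. So $Z_l$ has density at most $\sqrt m/(r\sqrt{2\pi})$.

Conditioning on $Z_0$, we find that (10) has probability at most $(12\nu^3D/A)^{k_1}$. The union over all pairs has probability at most $(12\nu^8D/A)^{k_1}\le\beta$. ∎

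### 5.5 Conclusion

Apply Lemma 9 with $\kappa=\delta,P\delta,\dots,P^{L-1}\delta$. We have $\mathbb E\|\theta_\tau\|_1\le2ms=\gamma/(4\phi)$, and therefore $\Pr[\|\theta_\tau\|_\infty>1]\le\gamma/4$. So, except with probability $2L\beta+\gamma/4=3\gamma/4$,
$$k(\delta)\le2^{-L}k(s)\le\frac{\nu-1}{\nu}<1.$$
Every edge of $\mathcal T_\tau$ then carries positive flow, and the forward run returns an exact CE. Lemma 5 adds at most $\gamma/4$ to the failure probability. Starting matrices that are not $D$-bounded account for the remaining term in the theorem.

There are at most $2T+1$ phases. Each uses $O(T)$ evaluations of $F$ and $O(1+\delta^{-2}\log D)$ flow computations; we abort if this budget is exceeded. The total time is $P^{O(L)}=(\nu D\phi/\gamma)^{O(\log\nu)}$. ∎
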